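\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\deH}{\partial\mathbb H^2}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\ioo}[2]{I_{(#1,#2)}}
\newcommand{\Syst}{\mathrm{Syst}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Cost}{\mathrm{Cost}}
\newcommand{\lt}{\mathsf l}
\newcommand{\rt}{\mathsf r}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
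\numberwithin{equation}{section}

\begin{document}

\title[A sharp entropy inequality for geodesic currents]{A sharp entropy inequality for geodesic currents and the growth of curve types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the entropy of a geodesic current $\mu$ on a closed surface of Euler characteristic $\chi<0$ is at most $\pi\sqrt{|\chi|\,i(\mu,\mu)}$, and that the currents attaining this bound form exactly Thurston's compactification of Teichm\"uller space. A discrete version of the argument shows that there are $\exp\big((1+o(1))\pi\sqrt{2|\chi|k}\big)$ mapping class group orbits of closed curves with at most $k$ self-intersections. As an application, we determine the growth rate of closed curves with bounded length and few self-intersections. It is the same for hyperbolic metrics, for Hitchin and maximal representations, and for the points with positive systole in their length spectrum compactifications.
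\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma=\G\backslash\HH^2$ be a closed oriented hyperbolic surface of genus $g$, and write $|\chi|=2g-2$. A geodesic current on $\Sigma$ is a Radon measure on the space of oriented geodesics of $\HH^2$ that is invariant under $\G$ and under reversal of orientation. Bonahon \cite{B1,B2} showed that the cone $\calC(\Sigma)$ of currents contains closed curves, measured laminations and, through Liouville currents, Teichm\"uller space, and that it carries a continuous intersection form $i$. The length functions of negatively curved metrics \cite{Otal} and of Hitchin and maximal representations \cite{MZ} are all of the form $i(\nu,\cdot)$.

Burger, Iozzi, Parreau and Pozzetti \cite{BIPP} decomposed an arbitrary current into pieces of two kinds: measured laminations, and currents with positive systole, which resemble Liouville currents up to multiplicative constants. The purpose of this paper is to prove an exact inequality on $\calC(\Sigma)$ whose extremal cases are these two models, and to use it to count curves.

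\medskip

A current $\mu$ can be regarded as a finite invariant measure for the geodesic flow. Its \emph{entropy} $h(\mu)$ is the Kolmogorov--Sinai entropy of the normalized measure, multiplied by the hyperbolic length of $\mu$ (see Section~\ref{sec:prelim}). This number does not depend on the hyperbolic metric, and $h$ is additive on $\calC(\Sigma)$. By a theorem of Birman and Series \cite{BS}, a current without self-intersection has zero entropy. Torkaman \cite{Tor} recently made this quantitative: she bounds the entropy of an ergodic current in terms of its self-intersection number and of the systole of $\Sigma$. We obtain the optimal bound. It holds for all currents and involves only the topology.

\begin{thm}\label{thm:main}
Every geodesic current $\mu$ on $\Sigma$ satisfies
\[
h(\mu)\leq\pi\sqrt{|\chi|\,i(\mu,\mu)}\,.
\]
Equality holds if and only if $\mu$ is a measured lamination or a multiple of the Liouville current of a hyperbolic structure on $\Sigma$.
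\end{thm}

If $\mu$ is the Liouville current of a negatively curved metric of area $V$, then $i(\mu,\mu)=\pi V/2$. In this special case the inequality is Katok's bound $\sqrt{2\pi|\chi|/V}$ for the entropy of the Liouville measure \cite{Katok}. Katok's proof uses a conformal class, which a general current does not have.

Since entropy is upper semicontinuous, the equality case is stable:

\begin{cor}\label{cor:stable}
If $\mu_n$ are currents with $i(\mu_n,\mu_n)>0$ and $h(\mu_n)^2/i(\mu_n,\mu_n)\to\pi^2|\chi|$, then every accumulation point of $[\mu_n]$ in $\PP\calC(\Sigma)$ lies in Thurston's compactification of Teichm\"uller space.
\end{cor}

We turn to counting. All closed curves in this paper are primitive, essential and unoriented, and are identified with their geodesic representatives. We denote by $k(c)$ the self-intersection number of $c$, and by $N(k)$ the number of mapping class group orbits of closed curves with $k(c)\leq k$. Mirzakhani found the asymptotic number of curves of bounded length within one orbit \cite{Mir,ES}; the number of orbits is the complementary problem. Following work of Sapir \cite{Sapir2}, Aougab and Souto \cite{AS} placed $N(k)$ between two exponentials in $\sqrt k$, with different constants. Their lower bound comes from random geodesics. We show that random geodesics give the true order of growth.

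\begin{thm}\label{thm:types}
As $k\to\infty$,
\[
\log N(k)\sim\pi\sqrt{2|\chi|\,k}\,.
\]
\end{thm}

The right hand side is also the Hardy--Ramanujan exponent for the partitions of $k$ with parts of $6g-6$ colours. Partitions do appear in the proof.

Our last results concern curves for which both length and self-intersection are bounded. Let $\nu$ be a current with \emph{positive systole}, that is, $\Syst(\nu):=\inf_c i(\nu,\delta_c)>0$. Set
\[
\calG_\nu(L,k):=\{c:\ i(\nu,\delta_c)\leq L,\ k(c)\leq k\}\,,\qquad m(\nu):=\inf_Y i(\nu,\calL_Y)\,,
\]
where $Y$ ranges over Teichm\"uller space and $\calL_Y$ is the Liouville current of $Y$. One has $m(\nu)>0$, and $m(\calL_Y)=\pi^2|\chi|$. For hyperbolic length, Sapir \cite{Sapir1} bounded $\log\#\calG_\nu(L,k)$ from above by a multiple of $\sqrt k\,\log(2+L/\sqrt k)$; see also \cite{Tor}.

\begin{thm}\label{thm:count}
Let $\nu$ be a current with positive systole. If $k,L\to\infty$ with
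\[
\log L=o(\sqrt k)\qquad\text{and}\qquad k\leq\frac{\pi^2|\chi|}{2\,m(\nu)^2}\,L^2\,,
\]
then $\log\#\calG_\nu(L,k)\sim\pi\sqrt{2|\chi|\,k}$.
\end{thm}

The growth rate thus depends neither on $L$ nor on $\nu$. The theorem applies to the length functions of Hitchin and maximal representations considered in \cite{MZ}. It also applies to every point of the domain of discontinuity that \cite{BIPP} constructs in the boundary of their length spectrum compactifications. For hyperbolic length, the upper limit on $k$ is the self-intersection number $L^2/(2\pi^2|\chi|)$ of a typical geodesic of length $L$ \cite{Lalley}, and we obtain:

\begin{cor}\label{cor:hyp}
If $k,L\to\infty$ with $\log L=o(\sqrt k)$, then the logarithm of the number of closed geodesics on $\Sigma$ with length at most $L$ and at most $k$ self-intersections is asymptotic to $\min\{L,\pi\sqrt{2|\chi|k}\}$.
\end{cor}

The equality case of Theorem~\ref{thm:main} tells us what these curves look like. Whichever length function is used to select them, most of them are distributed like a random geodesic of some hyperbolic metric.

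\begin{thm}\label{thm:typical}
Let $\nu$ be a current with positive systole, let $\kappa>0$, and let $U\subset\PP\calC(\Sigma)$ be an open set containing
\[
\calT(\nu,\kappa):=\Big\{[\calL_Y]:\ i(\nu,\calL_Y)\leq\pi\sqrt{|\chi|/(2\kappa)}\Big\}\,.
\]
Then
\[
\limsup_{L\to\infty}\frac1L\log\#\{c\in\calG_\nu(L,\kappa L^2):\ [\delta_c]\notin U\}<\pi\sqrt{2|\chi|\kappa}\,.
\]
\end{thm}

If $\calT(\nu,\kappa)$ is not empty, then by Theorem~\ref{thm:count} these exceptional curves form an exponentially small fraction of $\calG_\nu(L,\kappa L^2)$. If it is empty we may take $U=\varnothing$, which shows that the upper limit on $k$ in Theorem~\ref{thm:count} is optimal.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes normalizations and states the results that we quote. Section~\ref{sec:entropy} contains the proof of Theorem~\ref{thm:main}. We cut $\Sigma$ into ideal triangles. A geodesic entering a triangle turns left or right, and the entropy is at most the cost of any prediction of this turn from the past (Section~\ref{subsec:predict}). A current with few self-intersections is predictable, because geodesics that arrive from the left must mostly leave to the left (Sections~\ref{subsec:cross} and \ref{subsec:one}). The resulting one-dimensional problem is the one behind the limit shape of random partitions \cite{Vershik}. Its solution turns out to be Bonahon's equation for Liouville currents, and this gives the equality case (Sections~\ref{subsec:equality} and \ref{subsec:completion}). Decompositions of the Liouville measure along laminations also underlie Bridgeman's dilogarithm identities \cite{Bridgeman}.

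In Section~\ref{sec:discrete} we carry out the argument for a single closed curve. There we use the description of crossings by linked pairs \cite{CL}, and the sorting procedure of Gessel--Reutenauer and Burrows--Wheeler \cite{GR,BW}. In Section~\ref{sec:appl} we deduce the counting theorems.

\section{Preliminaries on geodesic currents}\label{sec:prelim}

We identify oriented geodesics of $\HH^2$ with pairs $(x,y)$ of distinct points of $\deH$, where $x$ is the backward endpoint. For $a\neq b$ in $\deH$, the open arc $\ioo ab$ consists of the points $x$ for which $(a,x,b)$ is positively oriented. The cone $\calC(\Sigma)$ has the weak* topology. If $\calD$ denotes the set of ordered pairs of oriented geodesics that cross, we set
\begin{equation}\label{eq:i}
i(\mu,\nu):=\tfrac14\,(\mu\times\nu)(\G\backslash\calD)\,.
\end{equation}

\begin{example}\label{ex:currents}
\noindent
\begin{enumerate}
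\item For a closed curve $c$, the current $\delta_c$ gives unit mass to each of the two orientations of each lift of $c$. We have $i(\delta_c,\delta_c)=2k(c)$.
\item For a marked hyperbolic structure $Y$, the Liouville current $\calL_Y$ is the measure $dx\,dy/(x-y)^2$ in the upper half plane model of the universal cover of $Y$. The number $i(\calL_Y,\delta_c)$ is the length $\ell_Y(c)$, and $i(\calL_Y,\calL_Y)=\pi^2|\chi|$ \cite{B2}.
\end{enumerate}
\end{example}

We write $\ell(\mu):=i(\calL_\Sigma,\mu)$ and $\ell(c):=\ell(\delta_c)$.

\begin{thm}[Bonahon \cite{B1,B2}]\label{thm:bonahon}
\noindent
\begin{enumerate}
\item The form $i$ is continuous, the set $\{\ell\leq1\}$ is compact, and multiples of closed curves are dense in $\calC(\Sigma)$.
\item A current is a measured lamination if and only if $i(\mu,\mu)=0$. The classes of Liouville currents and of measured laminations in $\PP\calC(\Sigma)$ form Thurston's compactification.
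\item A current $\mu$ without atoms is a Liouville current if and only if every positively oriented quadruple $(a,x,b,c)$ satisfies
\begin{equation}\label{eq:bonahon}
e^{-\mu(\ioo ax\times\ioo bc)}+e^{-\mu(\ioo xb\times\ioo ca)}=1\,.
\end{equation}
\end{enumerate}
\end{thm}

The atoms of a current are lifts of closed geodesics, and a current without atoms vanishes on the set of geodesics with a given endpoint \cite[\S8.2]{Martelli}. For such a current, the two masses in \eqref{eq:bonahon} depend continuously on $(a,x,b,c)$.

\begin{thm}[{\cite[Theorem~1.3 and Corollary~1.4]{BIPP}}]\label{thm:bipp}
The set $\Omega\subset\PP\calC(\Sigma)$ of classes with positive systole is open, and the mapping class group acts properly discontinuously on it. If $[\nu]\in\Omega$, there is $C$ with $\ell(c)\leq C\,i(\nu,\delta_c)$ for all closed curves $c$.
\end{thm}

By density, the last inequality extends to $\ell(\mu)\leq C\,i(\nu,\mu)$ for all currents $\mu$.

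\medskip

Let $\omega$ be a $\G$-invariant Radon measure on oriented geodesics, not necessarily invariant under reversal. The product of $\omega$ with arc length descends to a finite measure on $T^1\Sigma$ that is invariant under the geodesic flow, and every such measure arises in this way. We let $\Ent(\omega)$ be its total mass times the entropy of the associated probability measure, with $\Ent(0)=0$. For a current $\mu$ the total mass is $2\ell(\mu)$.

\begin{defn}
The \emph{entropy} of a geodesic current $\mu$ is $h(\mu):=\frac12\Ent(\mu)$.
\end{defn}

We use the following standard properties. The functional $\Ent$ is the integral of its values on ergodic components, and it vanishes on atomic measures. By Abramov's formula \cite{Abramov} it is unchanged by time changes, so it does not depend on the hyperbolic metric. It is upper semicontinuous because the flow is expansive \cite{Bowen2}. The geodesic flow of a hyperbolic surface has topological entropy one, attained by the Liouville measure. Hence
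\begin{equation}\label{eq:hL}
h(\mu)\leq\ell(\mu)\qquad\text{and}\qquad h(\calL_Y)=\pi^2|\chi|\,.
\end{equation}
In particular $i(\calL_\Sigma,\calL_Y)\geq\pi^2|\chi|$, which together with Theorem~\ref{thm:bipp} gives the two facts about $m(\nu)$ stated in the introduction. On passing to a cover of degree $d$, each of $h(\mu)$, $i(\mu,\mu)$ and $|\chi|$ is multiplied by $d$.

\begin{thm}[Bowen \cite{Bowen1}, Kifer \cite{Kifer}]\label{thm:kifer}
The number of closed curves with $\ell(c)\leq T$ is $e^{T+o(T)}$. For every closed subset $\calK$ of $\{\ell=1\}$,
\[
\limsup_{T\to\infty}\frac1T\log\#\{c:\ \ell(c)\leq T,\ \delta_c/\ell(c)\in\calK\}\leq\sup_\calK h\,.
\]
For every neighbourhood $W$ of $\calL_\Sigma/(\pi^2|\chi|)$, the proportion of the curves with $\ell(c)\leq T$ that satisfy $\delta_c/\ell(c)\in W$ tends to one.
\end{thm}

\section{Entropy and self-intersection}\label{sec:entropy}

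In this section we prove Theorem~\ref{thm:main}. We fix a maximal geodesic lamination $\lambda$ of $\Sigma$ with finitely many leaves. Its complement consists of $2|\chi|$ ideal triangles, whose sides are non-closed leaves. The words \emph{leaf} and \emph{triangle} will refer to the lift of $\lambda$ to $\HH^2$. Only countably many points of $\deH$ are endpoints of leaves.

An \emph{entrance} is a positively oriented triple $\sigma=(a,b,c)$ formed by the vertices of a triangle. It determines the arcs
\[
I_\sigma:=\ioo ab\,,\qquad J^1_\sigma:=\ioo bc\,,\qquad J^2_\sigma:=\ioo ca\,.
\]
The geodesics in $I_\sigma\times J^j_\sigma$ are said to \emph{pass $\sigma$ with exit $j$}. They enter the triangle through the side $(a,b)$. The group $\G$ acts freely on entrances with $6|\chi|$ orbits, and we choose a set $\calS$ of representatives.

\subsection{Predicting the exit}\label{subsec:predict}

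\begin{defn}
A \emph{prediction} is a $\G$-invariant family of Borel functions $q^1_\sigma,q^2_\sigma:I_\sigma\to(0,1)$ with $q^1_\sigma+q^2_\sigma=1$. Its \emph{cost} for a measure $\omega$ is
\[
\Cost(\omega,q):=\sum_{\sigma\in\calS}\Cost_\sigma(\omega,q)\,,\qquad
\Cost_\sigma(\omega,q):=\sum_{j=1,2}\int_{I_\sigma\times J^j_\sigma}-\log q^j_\sigma(x)\,d\omega(x,y)\,.
\]
\end{defn}

Let $J'\subset J$ be open arcs cut off by leaves, and let $x\notin\overline J$. We denote by $Q_x(J,J')\in[0,1]$ the product of the numbers $q^j_\sigma(x)$ over all pairs $(\sigma,j)$ with $J'\subset J^j_\sigma$ and $J^1_\sigma\cup J^2_\sigma\subset J$. For $y\in J'$, these are the entrances and exits passed by $(x,y)$ between the two leaves. There may be infinitely many of them.

\begin{lem}\label{lem:kraft}
If $J_1,\dots,J_n\subset J$ are pairwise disjoint arcs cut off by leaves, then $\sum_mQ_x(J,J_m)\leq1$.
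\end{lem}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Let $n\geq2$ and number the arcs in their order along $J$. Among the arcs cut off by leaves that lie in $J$, contain $J_1$ and are disjoint from $J_n$, there is a largest one. Its leaf is not approached by other leaves from the outside, so on that side it bounds a triangle. This triangle gives an entrance $\sigma$ with $J^1_\sigma\cup J^2_\sigma\subset J$, $J_1\subset J^1_\sigma$ and $J_n\subset J^2_\sigma$.

Since leaves do not cross, each $J_m$ lies in $J^1_\sigma$ or in $J^2_\sigma$. If $J_m\subset J^j_\sigma$, then $Q_x(J,J_m)\leq q^j_\sigma(x)\,Q_x(J^j_\sigma,J_m)$. By induction the sum is at most $q^1_\sigma(x)+q^2_\sigma(x)=1$.
\end{proof}

\begin{prop}\label{prop:predict}
If $\mu$ is a current without atoms, then $2h(\mu)\leq\Cost(\mu,q)$ for every prediction $q$.
\end{prop}

\begin{proof}
The geodesics that share an endpoint with a leaf form a $\mu$-null set, and we discard them. Both $\Ent$ and $\Cost(\cdot,q)$ are integrals over the ergodic decomposition. It therefore suffices to prove $\Ent(\omega)\leq\Cost(\omega,q)$ for a non-zero ergodic $\omega$ carried by the remaining geodesics.

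Each of these geodesics passes some entrance. So there are an entrance $\sigma_0=(a,b,c)$ and a compact arc $K\subset I_{\sigma_0}$ such that, with $J:=\ioo ba$, the set $X:=K\times J$ has positive measure. It is relatively compact. Hence $\omega(X)<\infty$, and the geodesics in $X$ cross the leaf $e:=(a,b)$ in a compact segment. As $e$ has trivial stabilizer, their tangent vectors along $e$ form a cross-section of the flow on $T^1\Sigma$.

The returns of $(x,y)\in X$ to this cross-section correspond to the elements $\gamma\in\G$ with $x\in\gamma K$ and $y\in\gamma J$. Let $\gamma(x,y)$ be the first return in positive time. The map $R(x,y):=\gamma(x,y)^{-1}(x,y)$ is invertible and preserves $\omega|_X$. If $h_R$ is its entropy for the normalized measure, Abramov's formula gives
\[
\Ent(\omega)=\omega(X)\,h_R\,.
\]

Let $\xi$ be the partition of $X$ by the value of $\gamma(x,y)$, and fix $o\in\HH^2$. The distance $d(o,\gamma(x,y)o)$ differs from the return time by a bounded amount, so it is integrable. Since $\G$ has exponential growth, $\xi$ has finite entropy. The past itinerary of $(x,y)$ determines the earlier returns, whose orbit points converge to $x$. Likewise the future itinerary determines $y$. Thus $\xi$ is generating, $x$ is a function of the past, and
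\[
h_R=H(\xi\mid\text{past})\leq H(\xi\mid x)\,.
\]

Fix $x\in K$ and let $\gamma=\gamma(x,y)$ for some $y$. An earlier return of $(x,y)$ would be an element $\gamma'$ with $\gamma J\subsetneq\gamma'J\subsetneq J$ and $x\in\gamma'K$, and these conditions do not involve $y$. So $\gamma(x,y')=\gamma$ for all $y'\in\gamma J$. Consequently, as $\gamma$ ranges over the values of $\gamma(x,\cdot)$, the arcs $\gamma J$ are pairwise disjoint. By Lemma~\ref{lem:kraft} the numbers $Q_x(J,\gamma J)$ have sum at most one, and Gibbs' inequality yields
\[
\omega(X)\,H(\xi\mid x)\leq\int_X-\log Q_x\big(J,\gamma(x,y)J\big)\,d\omega(x,y)\,.
\]
The integrand is the sum of $-\log q^j_\sigma(x)$ over the entrances that $(x,y)$ passes from $\sigma_0$ on, up to and excluding $\gamma(x,y)\sigma_0$. By ergodicity, almost every geodesic meets the cross-section at arbitrarily large positive and negative times. So each entrance that it passes is counted for exactly one of these visits, and the integral equals $\Cost(\omega,q)$.
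\end{proof}

\subsection{Crossings at an entrance}\label{subsec:cross}

Let $\mu$ be a current without atoms and let $\sigma=(a,b,c)$ be an entrance. We order $I_\sigma$ from $a$ to $b$ and consider on it the non-atomic measures
\[
\nu_j:=\mu(\,\cdot\times J^j_\sigma)\,,\qquad j=1,2\,.
\]
If $x<x'$, $y\in J^1_\sigma$ and $y'\in J^2_\sigma$, then $(x,x',y,y')$ is positively oriented, so $(x,y)$ and $(x',y')$ cross. The mass of such pairs is
\[
A_\sigma:=(\nu_1\times\nu_2)\{(x,x'):\ x<x'\}\,.
\]

\begin{lem}\label{lem:cross}
We have $\sum_{\sigma\in\calS}A_\sigma\leq i(\mu,\mu)$.
\end{lem}

\begin{proof}
Consider an unordered pair of unoriented crossing geodesics, with endpoints $p_1,p_2,p_3,p_4$ in positive cyclic order, indexed modulo $4$. It corresponds to eight elements of $\calD$, which are permuted transitively by the exchange of the two geodesics and the reversal of either one. These operations preserve $\mu\times\mu$.

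Suppose that one of the eight is counted in $A_\sigma$ for some entrance $\sigma$. Then $(x,x',y,y')=(p_j,p_{j+1},p_{j+2},p_{j+3})$ for some $j$, and a leaf separates $\{p_j,p_{j+1}\}$ from $\{p_{j+2},p_{j+3}\}$. The index $j$ determines $\sigma$, because at most one triangle has $x$, $y$ and $y'$ in three different arcs. Two consecutive indices cannot both occur, as the corresponding leaves would cross. Hence at most two of the eight elements are counted, each at most once. The sum is therefore at most $\frac28(\mu\times\mu)(\G\backslash\calD)$, which is $i(\mu,\mu)$ by \eqref{eq:i}.
\end{proof}

\subsection{The logistic prediction}\label{subsec:one}

We keep the notation of Section~\ref{subsec:cross}. For $x\in I_\sigma$ put
\[
F_1(x):=\mu(\ioo ax\times\ioo bc)\,,\quad F_2(x):=\mu(\ioo xb\times\ioo ca)\,,\quad s(x):=F_1(x)-F_2(x)\,.
\]
Both masses are finite, since the two boxes are relatively compact. The function $s$ is continuous and non-decreasing, and its increment over an arc is the $(\nu_1+\nu_2)$-measure of that arc. Thus $s$ sends $\nu_1+\nu_2$ to the Lebesgue measure on the interval $s(I_\sigma)$. For $\beta>0$ we define a prediction by
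\begin{equation}\label{eq:logistic}
q^1_\sigma:=\frac1{1+e^{-\beta s}}\,,\qquad q^2_\sigma:=\frac1{1+e^{\beta s}}\,.
\end{equation}

\begin{lem}\label{lem:one}
The prediction \eqref{eq:logistic} satisfies
\[
\Cost_\sigma(\mu,q)\leq\beta A_\sigma+\frac{\pi^2}{6\beta}\,,
\]
and equality implies $s(I_\sigma)=\R$.
\end{lem}

\begin{proof}
Write $f(t):=\log(1+e^{-\beta|t|})$ and $s^\pm:=\max\{\pm s,0\}$. Then $-\log q^1_\sigma=f(s)+\beta s^-$ and $-\log q^2_\sigma=f(s)+\beta s^+$, so that
\[
\Cost_\sigma(\mu,q)=\int_{s(I_\sigma)}f(t)\,dt+\beta\Big(\int s^-\,d\nu_1+\int s^+\,d\nu_2\Big)\,.
\]
The function $f$ is positive and $\int_\R f=\pi^2/(6\beta)$. As $A_\sigma$ is finite by Lemma~\ref{lem:cross}, it remains to show that the expression in parentheses equals $A_\sigma$.

The limit of $s$ is $-\nu_2(I_\sigma)\leq0$ at $a$ and $\nu_1(I_\sigma)\geq0$ at $b$. So there is $x_0\in\overline{I_\sigma}$ such that
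\[
P:=\nu_1\{x<x_0\}=\nu_2\{x>x_0\}<\infty\,.
\]
For every $x$, the number $|s(x)|$ is the $(\nu_1+\nu_2)$-measure of the arc between $x$ and $x_0$. Since the measures have no atoms, we get
\begin{align*}
\int s^-\,d\nu_1&=(\nu_1\times\nu_2)\{x<x'<x_0\}+\tfrac12P^2\,,\\
\int s^+\,d\nu_2&=(\nu_1\times\nu_2)\{x_0<x<x'\}+\tfrac12P^2\,.
\end{align*}
Finally $(\nu_1\times\nu_2)\{x<x_0<x'\}=P^2$, so the two integrals add up to $A_\sigma$.
\end{proof}

Summing over the $6|\chi|$ entrances in $\calS$, and using Proposition~\ref{prop:predict} and Lemma~\ref{lem:cross}, we obtain for every current without atoms and every $\beta>0$
\begin{equation}\label{eq:chain}
2h(\mu)\leq\Cost(\mu,q)\leq\beta\,i(\mu,\mu)+\frac{\pi^2|\chi|}\beta\,.
\end{equation}

\subsection{The case of equality}\label{subsec:equality}

\begin{lem}\label{lem:equality}
Let $\mu$ be a current without atoms with $h(\mu)=i(\mu,\mu)=\pi^2|\chi|$. Then \eqref{eq:bonahon} holds for every entrance $(a,b,c)$ and every $x\in\ioo ab$.
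\end{lem}

\begin{proof}
For $\beta=1$ both inequalities in \eqref{eq:chain} are equalities. By Lemma~\ref{lem:one} we have $s(I_\sigma)=\R$ for all $\sigma$. By Proposition~\ref{prop:predict} no prediction has smaller cost than $q$.

Let $p:=d\nu_1/d(\nu_1+\nu_2)$. The function $u\mapsto-p\log u-(1-p)\log(1-u)$ on $(0,1)$ decreases strictly as $u$ moves towards $p$. Replacing $q^1_\sigma$ by $(q^1_\sigma+p)/2$ would therefore lower the cost, unless $p=q^1_\sigma$ almost everywhere. Hence
\[
F_1(x)=\int_{-\infty}^{s(x)}\frac{dt}{1+e^{-t}}=\log(1+e^{s(x)})\,,\qquad F_2(x)=F_1(x)-s(x)=\log(1+e^{-s(x)})\,.
\]
It follows that $e^{-F_1(x)}+e^{-F_2(x)}=1$.
\end{proof}

To reach all quadruples, we vary the lamination and pass to finite covers.

\begin{lem}\label{lem:dense}
Let $U_1,U_2,U_3\subset\deH$ be open arcs with disjoint closures. There is a finite cover of $\Sigma$ with a maximal lamination with finitely many leaves, one of whose triangles in $\HH^2$ has a vertex in each $U_j$.
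\end{lem}

\begin{proof}
Choose $\gamma_j\in\G\smallsetminus\{1\}$ with both fixed points in $U_j$, let $a_j$ be the attracting one, and put $V_j:=\deH\smallsetminus U_j$. After replacing $\gamma_j$ by a power, the arcs $\gamma_j^nV_j$, $n\in\mathbb Z$, are pairwise disjoint. By ping-pong, the $\gamma_j$ freely generate a subgroup $\G_0$. Let $T$ be the ideal triangle with vertices $a_1,a_2,a_3$, and let $\Lambda$ consist of its three sides and of the axes of the $\gamma_j$. These six geodesics do not cross.

Let $\gamma\in\G_0$ be a reduced word whose first syllable is $\gamma_j^n$. The arc $\gamma_j^nV_j$ contains none of the six fixed points. By induction on the number of syllables, $\gamma$ sends the six fixed points into this arc, except that the fixed points of $\gamma_j$ stay in place when $\gamma=\gamma_j^n$. So a geodesic of $\gamma\Lambda$ either has both endpoints in $\gamma_j^nV_j$, or joins $a_j$ to this arc, or is the axis of $\gamma_j$. A geodesic of $\Lambda$ either has both endpoints in $V_j$ or ends at $a_j$. Therefore $\gamma\Lambda$ does not cross $\Lambda$.

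Thus $\Lambda$ projects to a lamination of $\G_0\backslash\HH^2$, with three closed leaves and three leaves spiralling onto them, and $T$ projects to a complementary region. The lamination lies in the convex core, which is compact. By Scott's theorem \cite{Scott}, the convex core embeds in a finite cover of $\Sigma$. There we complete the lamination to a maximal one with finitely many leaves, and $T$ remains one of its triangles.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}\label{subsec:completion}

Write $\mu=\mu_0+\mu_1$, where $\mu_0$ has no atoms and $\mu_1$ is atomic. Then $h(\mu)=h(\mu_0)$ and $i(\mu_0,\mu_0)\leq i(\mu,\mu)$. Taking the infimum over $\beta$ in \eqref{eq:chain} gives
\[
h(\mu)=h(\mu_0)\leq\pi\sqrt{|\chi|\,i(\mu_0,\mu_0)}\leq\pi\sqrt{|\chi|\,i(\mu,\mu)}\,.
\]
For a measured lamination both sides vanish. For a multiple of a Liouville current they agree by \eqref{eq:hL} and Example~\ref{ex:currents}.

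Conversely, assume that equality holds and that $\mu$ is not a measured lamination. After scaling we have
\[
h(\mu_0)=i(\mu_0,\mu_0)=i(\mu,\mu)=\pi^2|\chi|\,.
\]
These identities persist in every finite cover of $\Sigma$. By Lemmas~\ref{lem:equality} and \ref{lem:dense}, the current $\mu_0$ satisfies \eqref{eq:bonahon} for a dense set of quadruples, hence for all of them by continuity. By Theorem~\ref{thm:bonahon}(3), $\mu_0=\calL_Y$ for some $Y$. Finally, $i(\mu_0,\mu_0)=i(\mu,\mu)$ forces $i(\calL_Y,\mu_1)=0$, so $\mu_1=0$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Normalize $\ell(\mu_n)=1$ and let $\mu$ be the limit of a subsequence. Since $h$ is upper semicontinuous and $i$ is continuous, $h(\mu)^2\geq\pi^2|\chi|\,i(\mu,\mu)$. Now apply Theorems~\ref{thm:main} and \ref{thm:bonahon}(2).
\end{proof}

\section{Closed curves with few self-intersections}\label{sec:discrete}

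Theorem~\ref{thm:main} controls the curves whose length is comparable to $\sqrt k$. A curve with $k$ self-intersections may be much longer than this, and so may all its images under the mapping class group. The aim of this section is to prove the following bound, which is uniform in the length.

\begin{prop}\label{prop:upper}
For every $\varepsilon>0$ there is $C$ such that, for all $L\geq2$ and $k\geq1$,
\[
\#\{c:\ \ell(c)\leq L,\ k(c)\leq k\}\leq L^C\exp\Big(\big(\pi\sqrt{2|\chi|}+\varepsilon\big)\sqrt k\Big)\,.
\]
\end{prop}

We replace the lamination by a triangulation with one vertex. The vertex accounts for two extra triangles, and we make this loss negligible by working in a large cover.

Fix an integer $d\geq1$ and a number $\eta>0$. Let $\Sigma'=\G'\backslash\HH^2$ be a cover of $\Sigma$ of degree $d$, and let $p\in\Sigma'$ lie on no closed geodesic. Subdividing the Delaunay decomposition of $p$, we get a geodesic triangulation of $\Sigma'$ whose only vertex is $p$. It has $2(d|\chi|+1)$ triangles. In this section an \emph{entrance} is a triangle of $\Sigma'$ together with one of its three sides, so there are $6(d|\chi|+1)$ entrances. All constants may depend on $\Sigma$, $\eta$ and the triangulation.

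Let $c$ be a closed curve with $\ell(c)\leq L$ and $k(c)\leq k$. Discarding finitely many curves, we may assume that $c$ is longer than the diameter of every triangle in $\HH^2$.

\subsection{Sorting the passages}\label{subsec:sort}

A \emph{passage} is the $\G'$-orbit of a pair formed by an oriented lift of $c$ to $\HH^2$ and a triangle that it crosses. Both orientations of $c$ are used, and there are $O(L)$ passages. Each passage has an entrance, a turn $\lt$ or $\rt$ according as it leaves by the left or the right side, a predecessor and a successor.

Consider two distinct passages with the same entrance $\sigma$, lift them through the same triangle of $\HH^2$, and follow the two geodesics backwards. Distinct axes of $\G$ have no common endpoint. So we eventually reach a triangle that they enter by different sides and leave by the same side. We declare the passage that comes from the left to be the smaller one. This is a lexicographic order, hence a total order, on the passages with entrance $\sigma$.

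Listing their turns in this order gives a word $w_\sigma$ in the letters $\lt,\rt$. An \emph{inversion} is a pair formed by a letter $\rt$ and a later letter $\lt$.

\begin{lem}\label{lem:inv}
The numbers of inversions satisfy $\sum_\sigma\inv(w_\sigma)\leq2dk$.
\end{lem}

\begin{proof}
An inversion gives two lifts of $c$ that run through a common chain of triangles. The one that enters the chain on the left leaves it on the right, and vice versa, so they cross inside the chain. Two geodesics cross at most once, and the chain is the maximal common chain through the crossing point. Hence an unordered pair of unoriented lifts gives at most two inversions, one at each end of this chain. There are $d\,k(c)$ orbits of crossing pairs under $\G'$.
\end{proof}

\subsection{The cost of a passage}\label{subsec:cost}

Suppose that $w_\sigma$ contains $n$ letters $\lt$, and attach to its $j$-th letter the half-integer $s_j:=j-n-\frac12$. Call a letter \emph{misplaced} if it is $\rt$ with $s_j<0$, or $\lt$ with $s_j>0$. The number of inversions is the sum of the positions of the letters $\lt$, minus $1+\dots+n$. As there are equally many misplaced letters of each kind, this gives
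\begin{equation}\label{eq:frobenius}
\inv(w_\sigma)=\sum_{j\text{ misplaced}}|s_j|\,.
\end{equation}
(The word $w_\sigma$ is the boundary of a Young diagram of area $\inv(w_\sigma)$, and these $|s_j|$ are its Frobenius coordinates.) By Lemma~\ref{lem:inv}, misplaced letters have $|s_j|\leq2dk$.

We round $s_j$ to a number $\tilde s_j$ of the same sign. If $|s_j|\leq2dk$, then $|\tilde s_j|$ is the largest number of the form $\frac12(1+\eta)^m$, with $m\geq0$ an integer, that does not exceed $|s_j|$. Otherwise $|\tilde s_j|=\infty$. Set
\[
\beta:=\pi\sqrt{\frac{(1+\eta)(|\chi|+1/d)}{2k}}\,.
\]
At position $j$ we give the letter $\rt$ the probability $1/(1+e^{-\beta\tilde s_j})$, and the letter $\lt$ the complementary probability. The \emph{cost} of a passage is minus the logarithm of the probability of its actual turn.

\begin{lem}\label{lem:total}
The total cost of all passages is at most $2d\,t$, where
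\[
t:=\pi\sqrt{2(1+\eta)(|\chi|+1/d)\,k}\,.
\]
\end{lem}

\begin{proof}
Let $f(u)=\log(1+e^{-\beta|u|})$ as before. The cost of the $j$-th letter is $f(\tilde s_j)$, increased by $\beta|\tilde s_j|\leq\beta|s_j|$ if the letter is misplaced. The function $f$ is decreasing and convex on $[0,\infty)$, and $|\tilde s_j|\geq|s_j|/(1+\eta)$. Hence
\[
\sum_jf(\tilde s_j)\leq2\sum_{m\geq0}f\Big(\frac{m+1/2}{1+\eta}\Big)\leq\int_\R f\Big(\frac u{1+\eta}\Big)\,du=(1+\eta)\frac{\pi^2}{6\beta}\,.
\]
By \eqref{eq:frobenius} and Lemma~\ref{lem:inv}, the total cost is at most
\[
2dk\beta+(d|\chi|+1)(1+\eta)\frac{\pi^2}\beta=2d\,t\,.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}

Cut $c$ at a point none of whose preimages lies on an edge. The resulting arc has $2d$ oriented lifts to $\Sigma'$. Assign each passage to the lift containing the point at which it enters its triangle. This divides the passages into $2d$ non-empty \emph{runs} of consecutive passages. By Lemma~\ref{lem:total} some run has cost at most $t$, and we choose one. For each entrance $\sigma$ we list the passages of this run with entrance $\sigma$, in increasing order. We record:
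\begin{enumerate}
\item for each list, the sequence of the values $\tilde s_j$ attached to its passages;
\item for each list, the sequence of the turns of its passages;
\item the list and the place in it of the first passage of the run, and the same for the last passage.
\end{enumerate}

We claim that the record determines $c$ up to a bounded number of possibilities. Consider the list of an entrance $\sigma$, and remove from it the first passage of the run if it is there. Exactly two pairs (entrance, turn) lead to $\sigma$, one from the left and one from the right. The remaining passages of the list are the successors of the passages of these two kinds, the last passage of the run being excluded. By the definition of the order, those coming from the left precede those coming from the right, and each group is ordered like its predecessors. So (2) and (3) determine which place in which list follows any given place.

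Starting from the first passage, we thus recover the sequence of entrances and turns along the run. This determines, up to $\G'$, the triangles of $\HH^2$ containing the two ends of a lift of the arc. An element of $\G$ representing $c$ sends one end to the other, and only boundedly many elements of $\G$ send a point of a given triangle into another given triangle. The claim follows.

It remains to count the records. Each sequence in (1) is non-decreasing. It takes $O(\log 2k)$ possible finite values, each $O(k)$ times, and the values $\pm\infty$ each $O(L)$ times. There are therefore at most $L^{O(1)}\exp\big(O(\log^22k)\big)$ possibilities for (1) and (3) together.

Once (1) is fixed, the probabilities of Section~\ref{subsec:cost} define a product probability measure on the possible data (2). The actual data have probability at least $e^{-t}$, so there are at most $e^t$ possibilities for them. The number of curves is thus at most
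\[
L^{O(1)}\exp\big(t+O(\log^22k)\big)\,.
\]
Choosing $d$ large and $\eta$ small proves the proposition. \qed

\section{Applications to curve types and length functions}\label{sec:appl}

The lower bounds come from random geodesics, as in \cite{AS}. For Theorem~\ref{thm:types} we also need a short curve in each orbit. The next lemma is known (see \cite{AGPS}); we include a proof for completeness.

\begin{lem}\label{lem:short}
There is $C$ such that every closed curve with $k(c)\leq k$, where $k\geq1$, has an image of length at most $Ck$ under the mapping class group.
\end{lem}

\begin{proof}
There are finitely many orbits of simple curves, so let $k(c)\geq1$. Represent $c$ by a curve with $k(c)$ double points, viewed as a connected graph with $2k(c)$ edges. Add edges between its vertices until all faces are discs, and contract a spanning tree. Then delete edges separating distinct faces until a single face is left.

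What remains is a system of $2g$ loops that cuts $\Sigma$ into a $4g$-gon. Each deleted edge is a diagonal of this polygon, so $c$ is a word of length at most $8gk$ in the loops. Up to orientation preserving homeomorphism there are only finitely many such systems.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
The upper bound follows from Lemma~\ref{lem:short} and Proposition~\ref{prop:upper} with $L=Ck$.

For the lower bound fix a small $\varepsilon>0$. Let $W$ be a compact neighbourhood of $\calL_\Sigma/(\pi^2|\chi|)$ in $\{\ell=1\}$ that projects into $\Omega$ and on which $i(\mu,\mu)\leq(1+\varepsilon)/(\pi^2|\chi|)$. Put $T:=(1-\varepsilon)\pi\sqrt{2|\chi|k}$. By Theorem~\ref{thm:kifer} there are $e^{T+o(T)}$ curves with $\ell(c)\leq T$ and $\delta_c/\ell(c)\in W$. They satisfy
\[
k(c)=\tfrac12\,i(\delta_c,\delta_c)\leq\frac{(1+\varepsilon)T^2}{2\pi^2|\chi|}\leq k\,.
\]
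By Theorem~\ref{thm:bipp}, only finitely many mapping classes send a point of the projection of $W$ to another one. So each orbit contains boundedly many of these curves, and $\log N(k)\geq T+o(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Theorem~\ref{thm:bipp} the curves in $\calG_\nu(L,k)$ have length $O(L)$. Since $\log L=o(\sqrt k)$, Proposition~\ref{prop:upper} gives the upper bound.

For the lower bound, fix a small $\varepsilon>0$ and choose $Y$ with $i(\nu,\calL_Y)\leq(1+\varepsilon)m(\nu)$. Put $T:=(1-3\varepsilon)\pi\sqrt{2|\chi|k}$. By Theorem~\ref{thm:kifer} applied to $Y$, and by the continuity of $i$, there are $e^{T+o(T)}$ curves with $\ell_Y(c)\leq T$ and
\[
k(c)\leq\frac{(1+\varepsilon)T^2}{2\pi^2|\chi|}\leq k\,,\qquad
i(\nu,\delta_c)\leq\frac{(1+\varepsilon)^2\,m(\nu)\,T}{\pi^2|\chi|}\leq m(\nu)\sqrt{\frac{2k}{\pi^2|\chi|}}\leq L\,.\qedhere
\]
\end{proof}

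\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
For $k\leq L^2/(2\pi^2|\chi|)$ this is Theorem~\ref{thm:count} with $\nu=\calL_\Sigma$. For larger $k$, the count lies between the one for $k=L^2/(2\pi^2|\chi|)$ and the number of all closed geodesics of length at most $L$. Both are $e^{L+o(L)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Let $\calK$ be the set of currents $\mu$ with $i(\nu,\mu)\leq1$ and $i(\mu,\mu)\leq2\kappa$ such that $\mu=0$ or $[\mu]\notin U$. It is compact by Theorems~\ref{thm:bonahon} and \ref{thm:bipp}. The curves to be counted are those with $\delta_c/L\in\calK$.

Put $b:=\pi\sqrt{2|\chi|\kappa}$. By Theorem~\ref{thm:main} we have $h\leq b$ on $\calK$. If $h(\mu)=b$ for some $\mu\in\calK$, then $i(\mu,\mu)=2\kappa$ and $\mu$ is extremal, so that
\[
\mu=\sqrt{\frac{2\kappa}{\pi^2|\chi|}}\;\calL_Y
\]
for some $Y$. The condition $i(\nu,\mu)\leq1$ then says that $[\mu]\in\calT(\nu,\kappa)\subset U$, a contradiction. By upper semicontinuity there are $a>0$ and $\varepsilon>0$ with $h\leq a$ on $\calK$ and $(1+\varepsilon)a<b$.

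There are at most $e^{aL+o(L)}$ curves with $\ell(c)\leq aL$. The lengths of the other curves to be counted lie in finitely many intervals $[uL,(1+\varepsilon)uL]$, with $u\geq a$ independent of $L$. For a curve with length in such an interval, $\delta_c/\ell(c)$ belongs to the compact set
\[
\{\mu/\ell(\mu):\ \mu\in\calK,\ \ell(\mu)\geq u\}\,,
\]
on which $h\leq a/u$. By Theorem~\ref{thm:kifer} there are at most $e^{(1+\varepsilon)aL+o(L)}$ such curves. Summing over the intervals completes the proof.
\end{proof}

\end{document}
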